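# Sparse Jurdjevic–Quinn Control of Ideal Fluids by Arbitrarily Small Forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the incompressible Euler equation on a flat torus of dimension $d\ge2$, driven by a smooth force that is small in $L^1_tL^2_x$. Such a force barely changes energy and momentum. The question whether these are the only obstructions to controllability goes back to Shnirelman, who answered it for planar parallel flows.

We answer it for all smooth flows on the torus. Any two with the same energy and momentum are joined exactly by a smooth solution, with a force of size $\varepsilon$, in time $O(\log(1/\varepsilon))$. Between steady flows we find the minimal time up to a factor $1+o(1)$.

The proof turns small-scale kinetic energy into a sparse control, which is then chosen by steepest descent with hysteresis. As an application, every Lyapunov function of the Euler equation that is Lipschitz in $L^2$ depends only on energy and momentum.

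## 1. Introduction and main result

### 1.1 The context

An ideal fluid on a flat torus $\mathbb T=\mathbb R^d/\Lambda$, $d\ge2$, obeys
$$\partial_tu+P\operatorname{div}(u\otimes u)=f,\qquad \operatorname{div}u=0,\tag{1}$$
where $P$ is the Leray projector. For $f=0$, smooth solutions conserve energy and momentum. They also conserve quantities built on vorticity, which underlie Arnold's stability theory [2] but are not continuous in the energy norm. This raises a problem of *control by small forces*: can a force that is arbitrarily small in the energy norm take any flow to any other with the same energy and momentum?

The problem goes back to Shnirelman [17], who solved it for steady parallel flows in a planar channel. To the best of our knowledge, it has remained open for general flows, both in the plane and in higher dimension.

Two neighbouring theories leave it unanswered. The controllability theorems of [1, 7, 10, 14, 16] restrict the support or the dimension of the control, but allow it to be large. Convex integration [8, 18] produces very flexible weak solutions, but the errors of its smooth approximations are controlled only in negative norms.

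### 1.2 Control of the Euler equation by small forces

Integrals over a torus or a circle are averages, and $\|\cdot\|$ is the corresponding $L^2$ norm. A *field* is a smooth divergence-free vector field.

> **Control Constraint (U).** Fix $\varepsilon>0$. The force is smooth and $\int_0^T\|f(t)\|\,dt\le\varepsilon$.

Under **(U)**, the mean and the norm of $u$ change by at most $\varepsilon$.

Our strategy comes from Caponigro, Piccoli, Rossi and Trélat [4], who extended the Jurdjevic–Quinn method [11] to transport equations. They start from a drift that does not increase a Lyapunov function. They act with one localized bump at a time, placed where the Lie derivative is steepest, and use a hysteresis to prevent chattering.

We apply this idea to the averaged system
$$\partial_tU+P\operatorname{div}(U\otimes U+R)=0,\qquad R=R^T\ge0,\qquad \int\operatorname{tr}R=2E,\qquad \tfrac12\|U\|^2+E=\text{const}.\tag{2}$$
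Here $U$ is the large-scale velocity, $E>0$ is the energy stored at small scales, and the stress $R$ is the control. We shall prove that this control costs nothing in the sense of **(U)**.

The Lyapunov function $V=\frac12\|U\|^2$ is conserved by the drift, and its Lie derivative along the control is $\int R:\nabla U$. A *sparse* stress is concentrated at one point $x$ and has one direction $k$. Accordingly, we define the slope function and its maximum by
$$s_U(x,k)=-k\otimes k:\nabla U(x),\qquad \lambda(U)=\max_{x\in\mathbb T,\ |k|=1}s_U(x,k).$$

### 1.3 The main result

**Theorem 1 (Main Theorem).** *Let $u_0,u_1$ be fields with the same mean $\bar u$ and with $\|u_0-\bar u\|=\|u_1-\bar u\|=a>0$. For every $\varepsilon\in(0,a/2]$ there is a smooth solution of (1), with a force satisfying* **(U)**, *such that*
$$u(0)=u_0,\qquad u(T)=u_1,\qquad T\le Ca^{-1}\log(a/\varepsilon).$$
*The constant $C$ depends only on the torus.*

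Let $T_\varepsilon(u_0,u_1)$ be the infimum of the times in which such a transition is possible under **(U)**.

**Theorem 2.** *If moreover $u_0\ne u_1$ are steady solutions of the unforced equation, then*
$$\lim_{\varepsilon\to0}\frac{T_\varepsilon(u_0,u_1)}{\log(1/\varepsilon)}=\frac1{\lambda(u_0)}+\frac1{\lambda(-u_1)}.$$

Both results rest on the following algorithm. Fix a small $\eta>0$ and a hysteresis parameter $h\in(0,\frac12]$. Let $P_\Sigma$ be the orthogonal projection onto the fields with frequencies in a large box $\Sigma$ of the dual lattice. Set $t_0=0$, $Y(0)=P_\Sigma u_0$, and
$$B=\tfrac12\big(\|u_0\|^2+\eta^2-\|Y\|^2\big).$$

> **Step $i$.** At time $t_i$, choose a maximizer $(x_i,k_i)$ of $s_{Y(t_i)}$. Let $Y$ evolve by
> $$\dot Y=-P_\Sigma\operatorname{div}\big(Y\otimes Y+2B\,\delta_{x_i}\,k_i\otimes k_i\big)\tag{3}$$
> until the first time $t_{i+1}$ at which $s_Y(x_i,k_i)=(1-h)\lambda(Y)$, and then go to Step $i+1$.
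>
> Stop as soon as $\|Y-\bar u\|=\eta$.

The algorithm moves almost all the energy of $u_0-\bar u$ to small scales. Running it from $-u_1$ and reversing time gives the second half of the transition.

Section 2 introduces oscillating approximate solutions. Section 3 connects shear flows with a common direction, and Section 4 connects shear flows with different directions. Theorems 1 and 2 are proved in Sections 5 and 6. Section 7 contains an application.

## 2. Euler flows with fast oscillations

### 2.1 The cost of a transition

A *path* is a continuous, piecewise smooth family of fields $u(t)$, $0\le t\le T$, with constant mean. Its force is defined by (1), and its *cost* is $\int_0^T\|f\|\,dt$. Corners in time can be smoothed with an arbitrarily small change of cost.

For $\beta\ge0$, let $D_\beta(u,v)$ be the infimum of $\text{cost}+\beta T$ over all paths from $u$ to $v$, and write $D=D_0$. The triangle inequality holds. Fast linear interpolation and time reversal give, for fields of equal mean,
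$$D_\beta(u,v)\le\|u-v\|,\qquad D_\beta(u,v)=D_\beta(-v,-u).\tag{4}$$

We use the following principle for $D_\beta$ and for its variant $\bar D_\beta$ below.

**(P)** *Suppose that $D_\beta(X_s,X_{s'})\le C|s-s'|$, and that $D_\beta(X_s,X_{s+\tau})\le c\tau+o(\tau)$ as $\tau\downarrow0$ for each $s$. Then $D_\beta(X_0,X_S)\le cS$.*

Indeed, $s\mapsto D_\beta(X_0,X_s)$ is Lipschitz, with derivative at most $c$.

### 2.2 Laminates

The two-scale ansatz that follows is classical [5, 12]. For a $2\pi$-periodic function of $\vartheta$, brackets $\langle\cdot\rangle$ denote the average in $\vartheta$, and a tilde denotes the primitive of zero average. On functions of $(x,\vartheta)$, the operators $\nabla$ and $\operatorname{div}$ act at fixed $\vartheta$.

**Definition.** A *laminate* is a triple $X=(U,\phi,W)$, where:

- $U$ is a field;
- $\phi:O\to\mathbb R/2\pi\mathbb Z$ is smooth on an open set $O\subset\mathbb T$, and $\xi=\nabla\phi$ does not vanish;
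- $W(x,\vartheta)$ is smooth, compactly supported in $O$ with respect to $x$, and satisfies $\langle W\rangle=0$ and $W\cdot\xi=0$.

It is *polarized* if $O=\mathbb T$ and $W=F(x,\vartheta)k(x)$ with $F,k$ smooth and $|k|=1$. Its *density* is then $e=\frac12\langle F^2\rangle$ and its *flux* is $j=\frac12\langle F^3\rangle$.

Set $\Omega=(\widetilde W\otimes\xi-\xi\otimes\widetilde W)/|\xi|^2$. For $n\in\mathbb N$, define the field
$$u^n[X]=U+n^{-1}\operatorname{div}\big[\Omega(x,n\phi(x))\big]=U+(W+n^{-1}W^1)(x,n\phi(x)).$$
Here $W^1=\operatorname{div}\Omega$. Since $\Omega$ is antisymmetric, $W^1\cdot\xi=-\operatorname{div}\widetilde W$. Put
$$\bar D_\beta(X,X')=\limsup_{n\to\infty}D_\beta(u^n[X],u^n[X']).$$
A field is regarded as a laminate with $W=0$.

An integration by parts gives $\int G(x,n\phi(x))\to\int\langle G\rangle$ for every smooth $G$ compactly supported in $O$. Hence, if one phase is a restriction of the other,
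$$\bar D_\beta(X,X')\le\|U-U'\|+\|W-W'\|.\tag{5}$$

**Lemma 3.** *Let $X(t)$, $t_0\le t\le t_1$, be a smooth family of laminates with fixed $O$, with supports in a fixed compact subset of $O$, and with $\int U$ constant. Assume that $\partial_t\phi+U\cdot\xi=0$ on $O$. Let $\Pi$ be the orthogonal projection onto $\xi^\perp$, and set*
$$Z=\partial_tW+U\cdot\nabla W+W\cdot\nabla U+W\cdot\nabla W-(\operatorname{div}\widetilde W)\,\partial_\vartheta W,$$
$$r_0=\partial_tU+P\operatorname{div}\big(U\otimes U+\langle W\otimes W\rangle\big),\qquad r_1=\Pi\,(Z-\langle Z\rangle).$$
*Then $\bar D_\beta(X(t_0),X(t_1))\le\int_{t_0}^{t_1}(\beta+\|r_0\|+\|r_1\|)\,dt$.*

*Proof.* Let $u=u^n[X(t)]$. Since $\partial_t\phi+u\cdot\xi=-n^{-1}\operatorname{div}\widetilde W$, we have
$$\partial_tu+u\cdot\nabla u=\partial_tU+U\cdot\nabla U+Z(t,x,n\phi)+O(1/n).$$
Integration by parts in $\vartheta$ gives $\langle Z\rangle=\operatorname{div}\langle W\otimes W\rangle$. The component of $Z-\langle Z\rangle$ along $\xi$ has the form $\xi\,\partial_\vartheta p$ with $p$ periodic. At $\vartheta=n\phi$ it equals $\nabla[n^{-1}p(t,x,n\phi)]+O(1/n)$. Apply $P$ and let $n\to\infty$. ∎

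Every pair of smooth functions $e>0$ and $j$ is the density and flux of some profile. To see this, take $F_2$ supported in $(0,\pi)$ with $\langle F_2\rangle=0$, $\langle F_2^2\rangle=1$ and $\langle F_2^3\rangle=M$ large. Set $F_1(\vartheta)=-F_2(\vartheta+\pi)$ and
$$F=\sqrt{2e}\,(F_1\cos\mu+F_2\sin\mu).$$
Then $2j=(2e)^{3/2}M(\sin^3\mu-\cos^3\mu)$. This determines a smooth function $\mu$ with values in $(0,\pi/2)$.

**Lemma 4.** *Let $X=(U,\phi,Fk)$ be polarized, with density $e>0$ and flux $j$. Assume that $d=2$ or that $k$ is constant. Set*
$$\dot U=-P\operatorname{div}(U\otimes U+2e\,k\otimes k),\qquad \dot e=-\operatorname{div}(eU+jk)-2e\,k\otimes k:\nabla U.\tag{6}$$
*Let $U(t)=U+t\dot U+O(t^2)$ be a smooth family of fields with constant mean, and let $\phi(t)$ be the phase transported by it. Let $e_\tau=e+\tau\dot e+O(\tau^2)$. For small $\tau>0$ there is a polarized laminate $X_\tau$ with velocity $U(\tau)$, phase $\phi(\tau)$ and density $e_\tau$, such that*
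$$\bar D_\beta(X,X_\tau)\le\beta\tau+O(\tau^2).$$
*The constants are uniform for data bounded in $C^\infty$ with $e$ and $|\xi|$ bounded below.*

*Proof.* Let $k(t)$ be the normalized projection of $k-t\,k\cdot\nabla U$ onto $\xi(t)^\perp$. Put $W(t)=(F+t\dot F)k(t)$, where $-\dot F$ is obtained by subtracting the $\vartheta$-average from
$$U\cdot\nabla F+F\,k\otimes k:\nabla U+F\,k\cdot\nabla F-\operatorname{div}(\widetilde Fk)\,\partial_\vartheta F.$$
At $t=0$ we have $r_0=0$ and $k\cdot r_1=0$.

If $d\ge3$, then $k$ is constant. The part of $Z$ orthogonal to $k$ and $\xi$ at $t=0$ is then that of $F(\partial_tk+k\cdot\nabla U)$, which vanishes by the choice of $k(t)$. Thus $r_0$ and $r_1$ are $O(t)$ in all cases, and Lemma 3 bounds the transition by $\beta\tau+O(\tau^2)$.

Next,
$$\big\langle F^2k\cdot\nabla F-F\operatorname{div}(\widetilde Fk)\partial_\vartheta F\big\rangle=\big\langle F^2k\cdot\nabla F+\tfrac12F^2\operatorname{div}(Fk)\big\rangle=\operatorname{div}(jk).$$
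Hence $\langle F\dot F\rangle=\dot e$. Multiply $W(\tau)$ by a factor $1+O(\tau^2)$ to obtain the density $e_\tau$, and use (5). ∎

## 3. Thin jets exchange momentum between layers

In this section the torus is $(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(x_1,y)$. We identify a profile $U(y)$ with the shear flow $U(y)\mathbf e_1$. Time reversal and the reflection $x_1\mapsto-x_1$ show that $D$ is symmetric on such flows.

We send fast thin jets along closed material curves. As in the Orr mechanism [15], they gain energy when the shear shortens the curves and lose it when the curves lengthen. For a function $g(y)$, set
$$L(g)=\int\sqrt{1+g^2},\qquad \gamma(z)=\frac z{\sqrt{1+z^2}},\qquad \mathcal T[g]=L(g)^{-3}\gamma(g).$$

**Lemma 5.** *Let $\Theta(t,y)$ be smooth, periodic in $y$, and such that $\int\Theta_t=0$. Write $L(t)=L(\Theta_y(t))$. For every $q>0$,*
$$D\big(\Theta_t(t_0),\Theta_t(t_1)\big)\le\frac{\sqrt q}{L(t_0)}+\frac{\sqrt q}{L(t_1)}+\int_{t_0}^{t_1}\big\|\Theta_{tt}+q\,\partial_y\mathcal T[\Theta_y]\big\|\,dt.$$

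*Proof.* Take
$$U=\Theta_t\mathbf e_1,\qquad \phi=x_1-\Theta,\qquad W=v\,(\Theta_y,1),$$
where $v=\chi_\vartheta$ and $\chi(t,y,\vartheta)$ has zero average in $\vartheta$. The phase is transported by $U$. With $m=1+\Theta_y^2$, a direct computation gives
$$(\Theta_y,1)\cdot Z=(mv)_t+\tfrac12(mv^2)_y-m\chi_yv_\vartheta.\tag{7}$$

Let $\rho=\sqrt m/L$. Since $\int\rho=1$, there is a smooth periodic $b(t,y)$ with $\rho_t+(\rho b)_y=0$. Choose odd functions $\Phi,\Psi\in C_c^\infty(\mathbb R)$ such that $\frac1{2\pi}\int_{\mathbb R}\Phi'^2=q$ and $\Psi(\zeta)=\zeta$ near $\operatorname{supp}\Phi$. For small $\alpha>0$ and $|\vartheta|\le\pi$, set
$$\chi=\chi^0+\chi^1=\sqrt\alpha\,L^{-2}\Phi(\zeta)+\alpha\rho b\,\Psi(\zeta),\qquad \zeta=\frac{\vartheta}{\alpha\rho}.$$
For $v^0=\chi^0_\vartheta$ we have
$$mv^0=\alpha^{-1/2}\rho\,\Phi'(\zeta),\qquad m(v^0)^2=\alpha^{-1}L^{-2}\Phi'(\zeta)^2.$$

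The two terms of (7) that are quadratic in $\chi^0$ cancel, since each has the value $\alpha^{-1}L^{-2}\Phi'\Phi''\zeta_y$.

Near the support of $\chi^0$ we have $\chi^1=b\vartheta$. The terms linear in $\chi^0$ therefore add up to
$$(mv^0)_t+(b\,mv^0)_y-b_y\vartheta\,(mv^0)_\vartheta=\alpha^{-1/2}\big(\rho_t+(\rho b)_y\big)(\Phi'-\zeta\Phi'')=0.$$

The remaining terms are bounded uniformly in $\alpha$ and supported in $|\vartheta|\le C\alpha$. Hence $\|r_1\|=O(\sqrt\alpha)$.

Finally, $\langle v^2\rangle=qL^{-3}m^{-1/2}+O(\alpha)$ in $C^1$. Consequently
$$r_0=\big(\Theta_{tt}+q\,\partial_y\mathcal T[\Theta_y]\big)\mathbf e_1+O(\alpha),\qquad \|W\|^2=qL^{-2}+O(\alpha).$$
Apply Lemma 3, use (5) at both ends, and let $\alpha\to0$. ∎

The next statement is the periodic counterpart of Shnirelman's theorem [17]. We derive it from Lemma 5.

**Proposition 6.** *If two smooth profiles $U_0,U_1$ have zero mean and equal norms, then $D(U_0,U_1)=0$.*

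*Proof.* Fix a nonzero smooth profile $U$ of zero mean. For smooth $g$ of zero mean, $L(tU'+g)\ge c(1+|t|)$. Therefore
$$H_g=-\int_{\mathbb R}\partial_y\mathcal T[tU'+g]\,dt$$
is well defined, its integrand being $O((1+|t|)^{-2})$. Let $\mathcal H$ be the closed linear span of the $H_g$ in $L^2$.

*Motion along $\mathcal H$ is free to first order.* Choose $\kappa\in C_c^\infty(\mathbb R,[0,1])$ equal to $1$ on $[-N,N]$. Define $H_g^N$ by inserting $\kappa(t)$ in the integral. This function is smooth, and $\|H^N_g-H_g\|\le C/N$.

Fix any smooth $G$ of zero mean and put $U^\tau=U+\tau G$. Define $\Theta$ by
$$\Theta_{tt}=-\tau\kappa(t)\,\partial_y\mathcal T[tU'+g],\qquad \Theta_t=U^\tau\ \text{ and }\ \Theta_y=t(U^\tau)'+g\ \text{ for } t\ll0.$$
Then $\|\Theta_y-tU'-g\|_{C^1}=O(\tau(1+|t|))$.

Apply Lemma 5 with $q=\tau$, and let $t_0\to-\infty$ and $t_1\to+\infty$. For small $\tau$, the integrand is $O(\tau^2)$ on $[-N,N]$ and at most $C\tau/t^2$ elsewhere, where $C$ depends only on $U$ and $g$. Thus
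$$D(U^\tau,U^\tau+\tau H_g^N)\le C\tau/N+O(\tau^2).$$
Since $D$ is symmetric and $G$ is arbitrary, the same holds with $-H^N_g$. Concatenating finitely many such moves, using (4), and then letting $N\to\infty$, we obtain
$$D(U,U+\tau H)=o(\tau)\qquad\text{for every smooth } H\in\mathcal H.\tag{8}$$

*The space $\mathcal H$ contains $\{1,U\}^\perp$.* Let $p\in L^2$ be orthogonal to every $H_g$. We first show that $p\in H^1$.

Differentiate $\int pH_{rg}=0$ at $r=0$. The differentiated integrand is still $O((1+|t|)^{-2})$. With $L=L(tU')$, we obtain $\int p\,(Ag)'=\int A_1g$, where
$$A=\int_{\mathbb R}L^{-3}\gamma'(tU')\,dt,\qquad A_1=3\int_{\mathbb R}L^{-4}\Big(\int p\,\partial_y\gamma(tU')\Big)\gamma(tU')\,dt.$$
The function $A$ is positive and $C^1$, and $A_1$ is bounded. Hence $(pA)'=pA'-A_1+\text{const}$ belongs to $L^2$, and $p\in H^1$.

We may now integrate by parts to get $\int_{\mathbb R}\big(\int p'\,\mathcal T[tU'+g]\big)dt=0$. By dominated convergence, this identity extends to $g=rp'$ for every $r\in\mathbb R$. It then says that the positive Melnikov-type function
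$$M(r)=\int_{\mathbb R}L(tU'+rp')^{-2}\,dt$$
has zero derivative. If $U'$ and $p'$ were linearly independent, we would have $L(tU'+rp')\ge c(|t|+|r|)$, and so $M(r)\to0$ as $r\to\infty$. This is impossible. Therefore $p\in\operatorname{span}\{1,U\}$, as required.

*Conclusion.* Assume $U_0\ne0$, and join $U_0$ to $U_1$ by a smooth curve $U_s$ of smooth profiles with zero mean and constant norm. Its tangent is orthogonal to $1$ and $U_s$. Now (4), (8) and **(P)** give the result. ∎

## 4. Shear flows can be rebuilt locally and turned

A *plane flow* on $\mathbb R^d$ is $w(z)=F(\xi\cdot z)k$, where $\xi\ne0$, $|k|=1$, $k\cdot\xi=0$, and $F$ is smooth, $2\pi$-periodic and of zero mean. It is a steady solution, and its norm is $\langle F^2\rangle^{1/2}$.

Write $w\rightsquigarrow w'$ if, for every $\varepsilon>0$, there is a finite chain of plane flows from $w$ to $w'$ whose consecutive terms are joined by paths of total cost less than $\varepsilon$. Each of these paths may live on its own flat torus.

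This relation is transitive. It is invariant under isometries and dilations of space and under scaling of the amplitude, and it persists when coordinates are added. By Proposition 6, it holds between plane flows with the same $k$, $\xi$ and norm.

**Lemma 7.** *Let $X=(U,\phi,Fk)$ and $X'=(U,\phi',F'k')$ be polarized laminates. Assume that, for all $x,\vartheta_0,\vartheta_0'$,*
$$F(x,\xi(x)\cdot z+\vartheta_0)\,k(x)\ \rightsquigarrow\ F'(x,\xi'(x)\cdot z+\vartheta'_0)\,k'(x)\tag{9}$$
*as plane flows in $z$. Then $\bar D_\beta(X,X')=0$.*

*Proof.* Fix a small $\eta>0$. For small $\delta$, choose disjoint cubes $Q$ of side $\delta$ covering all but a fraction $\eta$ of $\mathbb T$. Let $x_Q$ be the centre of $Q$, and let $U_Q,\xi_Q,k_Q$ be the values at $x_Q$.

Take two cutoffs with values in $[0,1]$, obtained by rescaling fixed functions. The first, $\varrho_Q$, equals $1$ on the concentric cube $(1-3\eta)Q$ and is supported in $(1-2\eta)Q$. The second, $\hat\varrho_Q$, equals $1$ on $(1-\eta)Q$ and is supported inside $Q$. Let $O$ be the union of the interiors of the cubes $(1-\eta)Q$.

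By the Poincaré lemma, $U-U_Q$ is the divergence of an antisymmetric potential on $Q$. Cutting this potential off with $\hat\varrho_Q$ and subtracting its divergence from $U$, we get a field $U^\flat=U+O_\eta(\delta)$ of the same mean, equal to $U_Q$ on $(1-\eta)Q$.

*We first straighten the phase.* Let $\ell_Q$ be the affine Taylor polynomial of $\phi$ at $x_Q$, and let $\sigma=\delta^{3/2}$. For $0\le t\le\sigma$, define near $Q$
$$\phi^t=\ell_Q-t\,\xi_Q\cdot U_Q+(1-t/\sigma)(\phi-\ell_Q),\qquad g=\partial_t\phi^t+U\cdot\nabla\phi^t.$$
On any ball $|x-x_Q|\le C\delta$, we have $\nabla\phi^t=\xi_Q+O(\delta)$ and $g=O(\delta^{1/2})$. The same bounds hold for all derivatives in the scaled variables $(x-x_Q)/\delta$ and $t/\sigma$.

Let $J_Q=k_Q\otimes\xi_Q-\xi_Q\otimes k_Q$, so that $J_Q\nabla\phi^t=|\xi_Q|^2k_Q+O(\delta)$. Solve
$$(J_Q\nabla\phi^t)\cdot\nabla\psi_Q=g$$
by characteristics, with $\psi_Q=0$ on $x_Q+k_Q^\perp$. Then $\psi_Q=O(\delta^{3/2})$, together with its scaled derivatives. The field $b=\sum_QJ_Q\nabla(\hat\varrho_Q\psi_Q)$ satisfies
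$$\partial_t\phi^t+(U+b)\cdot\nabla\phi^t=0\ \text{ on } O,\qquad b=O_\eta(\delta^{1/2}),\qquad |\nabla b|+|\partial_tb|=O_\eta(\delta^{-1}).$$

Apply Lemma 3 to $(U+b,\phi^t,W^t)$, where $W^t=\sum_Q\varrho_QF(x_Q,\vartheta)\,\Pi^tk_Q$ and $\Pi^t$ projects onto $(\nabla\phi^t)^\perp$. Both residuals are $O_\eta(1/\delta)$, so the cost is $O_\eta(\sigma/\delta)$. Using (5) at both ends, we get
$$\bar D_\beta(X,M)\le C\sqrt\eta+C_\eta\sqrt\delta,\qquad M=\Big(U^\flat,\ \phi^\sigma,\ \sum_Q\varrho_QF(x_Q,\vartheta)k_Q\Big).$$
In each cube, $\phi^\sigma$ is affine with gradient $\xi_Q$.

Applying the same construction to $(-U,\phi',-F'k')$ and reversing time, we obtain an analogous laminate $M'$, with velocity $U^\flat$ and the same bound on $\bar D_\beta(M',X')$. Fix $\delta$ so that $C_\eta\sqrt\delta\le\sqrt\eta$.

*We then connect $M$ to $M'$.* Choose a finite set of phase shifts so fine that rounding a shift to this set changes each profile by at most $\eta$. For each cube and each pair of shifts in the set, choose a chain for (9) at $x_Q$, with cost at most $\eta$ divided by the number of cubes. By waiting at the last plane flow, give all these chains the same duration $S$.

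Along a chain, denote the velocity, pressure and force by $w_Q,p_Q,f_Q$, as functions of $(s,z)$. Write $w_Q=\operatorname{div}\Omega_Q$, where $(\Omega_Q)_{il}=\Delta^{-1}(\partial_lw_{Q,i}-\partial_iw_{Q,l})$. This potential is bounded with its derivatives, and it is continuous at the junctions of the chain.

The chains being fixed, replace $\varrho_Q$ in $M$ and $M'$ by a sharper cutoff $\varrho'_Q$, which again equals $1$ on $(1-3\eta)Q$ and is supported in $(1-2\eta)Q$. This costs at most $C\sqrt\eta$, however thin the transition layer is. For $0\le t\le S/n$, set
$$u=U^\flat+\sum_Qn^{-1}\operatorname{div}\Big[\varrho'_Q(x)\,\Omega_Q\big(nt,\ n(x-x_Q-tU_Q)\big)\Big].$$
For each $n$, use in each cube the chain whose shifts best match $u^n[M]$ at $t=0$ and $u^n[M']$ at $t=S/n$. The endpoint errors are at most $C\sqrt\eta+O(1/n)$.

Up to the gradient of $\sum_Q\varrho_Q'p_Q$, the expression $\partial_tu+u\cdot\nabla u$ equals
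$$n\sum_Q\Big[\varrho'_Qf_Q+(\varrho_Q'^2-\varrho'_Q)\,w_Q\cdot\nabla_zw_Q\Big]+O(1).$$
By periodic averaging, the first term contributes at most $\eta+o(1)$ to the cost. The second contributes at most $\eta$ if the transition layers are thin enough. The last term, and the duration, contribute $O(1/n)$.

Hence $\bar D_\beta(X,X')\le C\sqrt\eta$, where $C$ is independent of $\eta$. ∎

**Proposition 8.** *Any two plane flows with the same norm satisfy $w\rightsquigarrow w'$.*

*Proof.* We may assume that the norm is $1$. By Proposition 6, we may change profiles freely.

*The case $d=2$.* It suffices to connect a flow $w$ with wave vector $\mu(1,-c)$, where $\mu>0$ and $c\in\mathbb R$ are arbitrary, to $\sqrt2\sin y\,\mathbf e_1$. The general case then follows from invariance and transitivity.

Work on the torus whose lattice is generated by $(2\pi/\mu,0)$ and $(2\pi c,2\pi)$. Put $q=1+c^2$ and $N(a)=q+a^2/2$. For small $\delta>0$, solve
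$$\ddot a=qa/N(a)^2,\qquad a(0)=0,\qquad \dot a(0)=\delta.$$
Then $a\to\infty$, and $\frac12\dot a^2+q/N(a)=1+\frac12\delta^2$. Define
$$\Theta=cy+a\sin y,\qquad U=\dot a\sin y\,\mathbf e_1,\qquad \phi=\mu(x_1-\Theta),$$
$$m=1+\Theta_y^2,\qquad k=(\Theta_y,1)/\sqrt m,\qquad 2e=qm/N(a)^2.$$
The phase is transported by $U$. Since $\partial_y(2ek_1k_2)=-\ddot a\sin y$, the first equation of (6) holds at all times.

The function $\partial_te+2e\,k\otimes k:\nabla U$ depends only on $(t,y)$. Its mean is
$$-\frac{qa\dot a}{2N^2}+\frac{qa\dot a}{2N^2}=0.$$
Since $k_2>0$, there is a smooth $j(t,y)$ for which the second equation of (6) also holds.

On an interval $[0,t_1]$, let $X(t)$ be a smooth family of polarized laminates with these data. Laminates with equal velocity, phase and density satisfy (9), by Proposition 6. Lemmas 4 and 7 therefore give $\bar D_0(X(t),X(t+\tau))=O(\tau^2)$, uniformly in $t$. Subdividing the interval, we find $\bar D_0(X(0),X(t_1))=0$.

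At $t=0$ we have $2e=1$, and Lemma 7 lets us replace the profile by $\sqrt2\sin\vartheta$. The corresponding fields are $\delta\sin y\,\mathbf e_1+w(n\,\cdot)$, with $w$ sinusoidal. As $t_1\to\infty$, we have $\|W\|^2=q/N\to0$ and $\dot a^2\to2+\delta^2$. Thus
$$\limsup_{n\to\infty} D\big(w(n\,\cdot),\ \sqrt2\sin y\,\mathbf e_1\big)\le2\delta.$$
Proposition 6 gives $w\rightsquigarrow w(n\,\cdot)$, and $\delta$ is arbitrary. This settles the planar case.

*The case $d\ge3$.* We first change the wave vector while keeping $k$ fixed. Let $\xi,\xi''\in k^\perp$ be independent. Choose $b$ in their span with $b\cdot\xi=1$ and $b\cdot\xi''=0$. Let $g$ be smooth, odd and $2\pi$-periodic, with $g(s)=s$ on most of $[-\pi,\pi]$. The DiPerna–Majda flow [9]
$$u=\sqrt2\sin\big(\xi\cdot z+\delta t\,g(\xi''\cdot z)\big)\,k-\delta\,g(\xi''\cdot z)\,b$$
solves (1) with $f=0$.

At $t=0$ and $t=1/\delta$, it is arbitrarily close in $L^2$ to the sinusoidal plane flows with wave vectors $\xi$ and $\xi+\xi''$, respectively. In at most two such moves, we can reach any nonzero wave vector in $k^\perp$.

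To pass from $(k,\xi)$ to $(k',\xi')$, move $\xi$ into a plane containing $k$ and $k'$, apply the planar case, and then move the wave vector to $\xi'$. ∎

## 5. Proof of Theorem 1

By Lemma 7 and Proposition 8, polarized laminates with the same velocity $U$ and density $e>0$ are at zero distance from each other. We may therefore denote any of them by $(U,e)$. From (5),
$$\bar D_\beta\big((U,e),(U',e')\big)\le\|U-U'\|+\|\sqrt{2e}-\sqrt{2e'}\|.\tag{10}$$

Call a constant unit vector $k$ *admissible* if it is orthogonal to a nonzero vector of the dual lattice. Admissible vectors are dense in the sphere, and each one is the direction of a laminate with a linear phase. For admissible $k$ and any smooth $j$, Lemma 4 gives
$$\bar D_\beta\big((U,e),(U+\tau\dot U,e+\tau\dot e)\big)\le\beta\tau+O(\tau^2),\tag{11}$$
with $\dot U,\dot e$ as in (6).

The proof has three steps.

- **Step 1.** Small-scale energy can be moved anywhere at no cost.
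- **Step 2.** Trajectories of (2) can be followed at no cost.
- **Step 3.** The algorithm stops in logarithmic time and yields the transition.

**Proof of Step 1.** Let $k$ be admissible, let $J$ be smooth, and suppose that $e_s=e-s\,k\cdot\nabla J$ is positive for $0\le s\le1$. Apply (11) at $(U,e_s)$ with flux $j=MJ$ and duration $\tau/M$. Together with (10), this gives
$$\bar D_\beta\big((U,e_s),(U,e_{s+\tau})\big)\le C\tau/M+O_M(\tau^2),$$
with $C$ independent of $M$. The left side is therefore $o(\tau)$, and **(P)** gives $\bar D_\beta((U,e_0),(U,e_1))=0$.

Now let $e,e'>0$ have the same mean. For a basis of admissible vectors $k_i$, we can write $e'-e=-\sum_i k_i\cdot\nabla J_i$. A sufficiently fine polygon made of moves of the above type joins $e$ to $e'$ through positive densities.

Thus $\bar D_\beta$ depends on $e$ only through $E=\int e$. From now on we write $(U,E)$.

**Proof of Step 2.** Let $R\ge0$ be smooth and symmetric, with $\int\operatorname{tr}R=2E$. We claim that, for
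$$\dot U=-P\operatorname{div}(U\otimes U+R),\qquad \dot E=-\int R:\nabla U,$$
we have
$$\bar D_\beta\big((U,E),(U+\tau\dot U,E+\tau\dot E)\big)\le\beta\tau+o(\tau).\tag{12}$$

Suppose first that $R=\sum_i2\theta_ie_i\,k_i\otimes k_i$ is a finite sum, where the $k_i$ are admissible, $e_i>0$, $\int e_i=E$, $\theta_i>0$ and $\sum_i\theta_i=1$. Apply (11) successively with direction $k_i$, zero flux and duration $\theta_i\tau$. Before each application, use Step 1 to make the density proportional to $e_i$. The final state is $(U,E)+\tau(\dot U,\dot E)+O(\tau^2)$, which proves (12) in this case.

Such sums, which go back to Nash [13], approximate every $R$ in $C^1$. Indeed, write $R(x)+\delta I$ as the covariance of a centred Gaussian and pass to polar coordinates. This gives
$$R(x)+\delta I=\int_{|k|=1}c(x,k)\,k\otimes k\,dk$$
with $c$ smooth and positive. Take Riemann sums with admissible nodes, normalize the trace, and let $\delta\to0$. By (10), the estimate (12) passes to the limit.

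It now follows from **(P)** that every piecewise smooth trajectory of (2) on $[0,T]$ satisfies
$$\bar D_\beta\big((U(0),E(0)),(U(T),E(T))\big)\le\beta T.\tag{13}$$

**Proof of Step 3.** The scaling $u\mapsto a\,u(at,x)$ reduces the theorem to $a=1$.

The symmetric part of $\nabla Y$ is trace-free, and its squared norm is $\frac12\|\nabla Y\|^2$. By Poincaré's inequality,
$$\lambda(Y)\ge c_0\,y,\qquad y=\|Y-\bar u\|,$$
where $c_0>0$ depends only on the torus. The drift in (3) conserves $\|Y\|$, so
$$\dot B=2B\,s_Y(x_i,k_i)\ge2(1-h)\lambda(Y)B\ge c_0yB,\qquad 2B=1+\eta^2-y^2.\tag{14}$$
In particular, $Y$ stays bounded in a finite-dimensional space and is Lipschitz in time. Since $\lambda(Y)\ge c_0\eta$ until the algorithm stops, the hysteresis keeps the switching times uniformly separated.

While $y\ge\frac12$, the quantity $B\le1$ grows at exponential rate at least $c_0/2$. Afterwards $B\ge\frac38$, and (14) gives $\dot y\le-3c_0/8$. Therefore:
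$$\text{once } B\ge b,\ \text{the algorithm stops within time } C\big(1+\log(1/b)\big).\tag{15}$$
Since $B(0)\ge\eta^2/2$, it stops at a time $T_0(\eta)\le C\log(1/\eta)$, whatever the size of $\Sigma$.

We next turn $Y$ into a trajectory of (2), using the mollified stress of [6]. Let $K$ be the Fejér kernel of the box $\Sigma$. Thus $K\ge0$, $\int K=1$, $0\le\widehat K\le1$, and $\widehat K$ is supported in $\Sigma$. Set
$$U=K*Y,\qquad 2E=\|Y\|^2-\|U\|^2+2B,$$
$$R=K*(Y\otimes Y)-U\otimes U+2B\,K(\cdot-x_i)\,k_i\otimes k_i.$$
By Jensen's inequality, $R\ge0$. Convolving (3) with $K$ shows that $(U,E,R)$ satisfies (2).

Choose $\Sigma$ so large that $\|U(0)-u_0\|\le\eta$ and $2E(0)\le4\eta^2$. At the stopping time, $\|U-\bar u\|\le\eta$ and $1\le2E\le1+\eta^2$. By (5), (10) and (13),
$$\bar D_\beta\big(u_0,(\bar u,\tfrac12)\big)\le5\eta+\beta T_0(\eta).$$
Run the algorithm from $-u_1$, call its stopping time $T_1(\eta)$, and reverse time. This bounds $\bar D_\beta((\bar u,\frac12),u_1)$ in the same way. Hence
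$$D_\beta(u_0,u_1)\le10\eta+\beta\big(T_0(\eta)+T_1(\eta)\big).$$

Take $\beta=\eta=\varepsilon/\log^2(1/\varepsilon)$. There is then a smooth path from $u_0$ to $u_1$ with
$$\text{cost}+\eta T\le\eta\big(11+T_0(\eta)+T_1(\eta)\big).\tag{16}$$
For $\varepsilon$ below a threshold $\varepsilon_0$ that depends only on the torus, its cost is at most $\varepsilon$ and its duration is at most $C\log(1/\varepsilon)$. For $\varepsilon_0\le\varepsilon\le\frac12$, use the path constructed for $\varepsilon_0$. ∎

## 6. Minimal time between steady flows

We prove Theorem 2 by comparing the algorithm with the classical relative energy inequality; see [3]. Normalize $a=1$, and write $\lambda_0=\lambda(u_0)$ and $\lambda_1=\lambda(-u_1)$.

*Lower bound.* Along any solution,
$$\frac d{dt}\|u-u_0\|\le\lambda_0\|u-u_0\|+\|f\|.$$
Under **(U)**, this inequality and its time reversal give
$$\|u(t)-u_0\|\le\varepsilon e^{\lambda_0t},\qquad \|u(t)-u_1\|\le\varepsilon e^{\lambda_1(T-t)}.$$
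Choosing $t$ with $\lambda_0t=\lambda_1(T-t)$, we obtain
$$T\ge\big(\lambda_0^{-1}+\lambda_1^{-1}\big)\log\frac{\|u_0-u_1\|}{2\varepsilon}.$$

*Upper bound.* Consider the trajectory of Step 3, and set $\mathcal R=\frac12\|U-u_0\|^2+E$. Since $u_0$ is steady, (2) gives
$$\dot{\mathcal R}=-\int\big((U-u_0)\otimes(U-u_0)+R\big):\nabla u_0\le2\lambda_0\mathcal R,\qquad \mathcal R(0)\le3\eta^2.$$
Since $0\le\widehat K\le1$, we also have $\|Y-U\|^2\le\|Y\|^2-\|U\|^2\le2E$. Hence
$$\|Y(t)-u_0\|\le2\sqrt{\mathcal R}\le4\eta e^{\lambda_0t}.$$

The function $\lambda$ is lower semicontinuous in $L^2$, because it is the supremum of $\int(k\cdot Y)(k\cdot\nabla\varrho)$ over unit vectors $k$ and smooth probability densities $\varrho$. Choose $r\in(0,\frac12)$ such that $\lambda(Y)\ge(1-h)\lambda_0$ whenever $\|Y-u_0\|\le r$.

Up to the time $t^*=\lambda_0^{-1}\log(r/4\eta)$, the algorithm does not stop, and (14) gives $\dot B\ge2(1-h)^2\lambda_0B$. Thus $B(t^*)\ge c_h\eta^{4h}$. By (15),
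$$T_0(\eta)\le\big(\lambda_0^{-1}+Ch\big)\log(1/\eta)+C_h,$$
with $C$ independent of $h$. The same bound holds for $T_1$, with $\lambda_1$ in place of $\lambda_0$.

Insert these bounds in (16). Let $\varepsilon\to0$, and then $h\to0$. ∎

## 7. Application to Lyapunov functions

**Corollary 9.** *Let $\mathcal V$ be a real function on fields that is Lipschitz for the $L^2$ norm and nonincreasing along smooth unforced Euler solutions. Then $\mathcal V$ depends only on energy and momentum.*

*Proof.* Let $u$ be a smooth forced solution, and let $v$ be the local unforced solution with $v(0)=u(t)$. Then $\|u(t+\tau)-v(\tau)\|=\tau\|f(t)\|+o(\tau)$. Hence
$$\frac d{dt}\mathcal V(u)\le\operatorname{Lip}(\mathcal V)\,\|f\|$$
almost everywhere. By Theorem 1, $\mathcal V(u_1)\le\mathcal V(u_0)$ whenever $u_0$ and $u_1$ have the same energy and momentum. Exchange their roles. ∎

Theorem 1 also applies at high Reynolds number. Once a path of cost $\varepsilon$ is fixed, it solves the Navier–Stokes equation with force $f-\nu\Delta u$. For all sufficiently small $\nu$, this force has norm at most $2\varepsilon$ in $L^1_tL^2_x$.

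## 8. Conclusion and open questions

On flat tori of every dimension $d\ge2$, energy and momentum are the only obstructions to steering an ideal fluid by small forces. Between steady flows, sparse steepest descent with a small hysteresis attains the minimal time to leading order.

Several questions remain. Our argument does not treat domains with boundary. It gives no useful bound on the derivatives of the solution, and hence no explicit range of viscosities. It would also be interesting to know whether the force can be confined to a fixed small region, or replaced by a single $L^2$-small perturbation of the initial datum.
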